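\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=red]{hyperref}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\mathrm{val}}
\newcommand{\polylog}{\mathrm{polylog}\,}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Multiple-Choice Subset Sum in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized $(n+t)\cdot t^{o(1)}$-time algorithm for Multiple-Choice Subset Sum, where $n$ is the total number of input integers and $t$ is the target. The algorithm lists all attainable sums up to $t$, and for this task it is optimal up to the factor $t^{o(1)}$. To our knowledge, all earlier bounds are at least quadratic in $n+t$ in the worst case, although the special case Subset Sum has had a near-linear algorithm for almost a decade [Bringmann'17]. We obtain the result by adapting the sparse-or-dense approach to Partition [Chen, Lian, Mao, and Zhang'24] to exact sumsets of arbitrary sets.
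\end{abstract}

\section{Introduction}

\paragraph{Subset Sum} In Subset Sum, we are given $n$ positive integers and a target $t$, and we look for a subset with the largest sum that is at most $t$. Bellman's dynamic program~\cite{Bel57} takes $O(nt)$ time. Koiliaris and Xu~\cite{KX19} reduced this to $\widetilde O(t\sqrt n+n)$\footnote{The notation $\widetilde O(\cdot)$ suppresses factors polylogarithmic in $n$ and $t$.}, and Bringmann~\cite{Bri17} reached $\widetilde O(n+t)$ with a randomized algorithm that lists all subset sums up to $t$. Jin and Wu~\cite{JW19} found an algebraic algorithm with the same bound, and Chan~\cite{Cha26} found a deterministic one.

\paragraph{Multiple-Choice Subset Sum} In the multiple-choice version~\cite{Pis99,KPP04}, the input consists of nonempty sets $A_1,\ldots,A_m$ of non-negative integers, called \emph{classes}, and a target $t$. We must take exactly one integer from each class, and again the sum should be as large as possible without exceeding $t$. We write $n=\sum_i|A_i|$ for the input size and $w$ for the largest input integer. Subset Sum is the case $A_i=\{0,a_i\}$.

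Much less is known here (see Table~\ref{table:mcss}). Dynamic programming still takes $O(nt)$ time, and adding the classes one by one with FFT takes $\widetilde O(n+mt)$ time. Pisinger~\cite{Pis99} gave an $O(nw)$-time algorithm. Very recently, Pawlewicz~\cite{Paw26} gave an $O(n+w^4)$-time algorithm for the more general Multiple-Choice Knapsack problem. (Without profits, the usual proximity argument and the color-coding of~\cite{Bri17} can be combined to get $\widetilde O(n+w^2)$.) When $n$, $m$ and $w$ are all of order $t$, none of these bounds is better than quadratic.

The near-linear algorithms for Subset Sum do not carry over. Those of Bringmann and Chan treat integers of different magnitudes separately, and so could take two integers from the same class. That of Jin and Wu relies on each factor of the generating function being a binomial. This leaves the following question.
\begin{center}
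\emph{Can Multiple-Choice Subset Sum be solved in time almost linear in $n+t$?}
\end{center}

\paragraph{Sumsets of Many Sets} The attainable sums form the sumset $A_1+\cdots+A_m$. Bringmann and Nakos~\cite{BN21} showed how to compute such a sumset, over the integers or modulo a given number, in time near-linear in the size of the input and the output. However, the full sumset can have $\Theta(mt)$ elements, and reducing it modulo a number mixes the sums below $t$ with those above $t$. What we need is the first $t+1$ entries of an $m$-fold Boolean convolution.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given an instance of Multiple-Choice Subset Sum, runs in
\[
(n+t)\cdot 2^{O(\sqrt{\log t\,\log\log t})}
\]
time and returns a subset of $(A_1+\cdots+A_m)\cap[0,t]$. With probability at least $1-t^{-2}$, it returns the whole set. For any returned sum, a choice of integers attaining it can be found within the same time bound.
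\end{theorem}

The input has size $n$ and the output can have size $t+1$, so Theorem~\ref{thm:main} is optimal up to the factor $t^{o(1)}$. This factor is larger than polylogarithmic, and we do not obtain $\widetilde O(n+t)$. The error is one-sided and can be reduced by repetition. A simple encoding, given in Appendix~\ref{app:reduce}, extends the theorem to vectors.

\begin{corollary}\label{cor:vector}
Fix $d\geq 1$. Given nonempty sets $A_1,\ldots,A_m\subseteq\mathbb Z_{\geq0}^d$ of total size $n$, we can list $(A_1+\cdots+A_m)\cap[0,t]^d$ in $(n+t^d)\cdot t^{o(1)}$ time with probability at least $1-t^{-2}$.
\end{corollary}

The main ingredient is a pruning lemma for sumsets (Lemma~\ref{lem:prune}). It makes no assumption on the structure of the sets, and it may be useful elsewhere.

\begin{table}[!ht]
\centering
\caption{Pseudopolynomial algorithms. A star (*) marks an algorithm designed for Multiple-Choice Knapsack, and a dagger (\dag) marks a randomized algorithm.}
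\label{table:mcss}
\begin{tabular}{cc}
\toprule
Running Time & Reference\\
\midrule
\multicolumn{2}{c}{Subset Sum}\\
\midrule
$O(nt)$ & Bellman~\cite{Bel57}\\
$\widetilde O(t\sqrt n+n)$ & Koiliaris and Xu~\cite{KX19}\\
$\widetilde O(n+t)$ & \dag Bringmann~\cite{Bri17}, \dag Jin and Wu~\cite{JW19}, Chan~\cite{Cha26}\\
$O(n+w^{1+o(1)})$ & Chen, Mao and Zhang~\cite{CMZ26}, Jin and Mao~\cite{JM26}\\
\midrule
\multicolumn{2}{c}{Multiple-Choice Subset Sum}\\
\midrule
$O(nt)$ & *Dynamic programming, see~\cite{KPP04}\\
$\widetilde O(n+mt)$ & Repeated FFT\\
$O(nw)$ & Pisinger~\cite{Pis99}\\
$O(n+w^4)$ & *Pawlewicz~\cite{Paw26}\\
$(n+t)\cdot t^{o(1)}$ & \dag This Paper\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Technical Overview}
The difficulty is already visible with two magnitudes. Suppose that each class has some small integers, including $0$, and some large integers. Suppose also that the small integers can never add up to more than $O(t)$, and that we want to use exactly one large integer. The class that supplies the large integer must not supply a small one. We can merge the classes along a tree, keeping at each node the sums with no large integer and the sums with one. But a set of the second kind can have $\Theta(t)$ elements at every node, which gives $\Theta(mt)$ in total.

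We follow the idea that Chen, Lian, Mao, and Zhang~\cite{CLMZ24a} introduced for approximating Partition. If the sets on a level of the tree have a small total size, they compute the level by sparse convolution. If not, a theorem of Szemer\'edi and Vu~\cite{SV06} gives a long arithmetic progression in the sumset, so the answer is essentially known and the level can be skipped. We cannot apply this directly. We need an exact answer, and our dense sets are never added to each other, since only one large integer is used. We therefore apply the idea to individual integers: the dense part of the instance is skipped because its contribution is already known, and the part that remains is sparse.

Divide the classes into $q$ blocks. For block $i$, let $F_i$ be the set of its small sums and $V_i$ the set of its large integers. Let $S=F_1+\cdots+F_q$, let $S_{-i}$ be this sum without $F_i$, and let $V=\bigcup_iV_i$. The answer lies between two sets that are easy to compute:
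\[
\bigcup_i\,(V_i+S_{-i})\ \subseteq\ \text{answer}\ \subseteq\ V+S.
\]
We recurse into each block, but only with the large integers that can reach a sum left undecided by these bounds. We show that the $q$ subproblems together are only a polylogarithmic factor larger than the original problem. The proof has two steps.
\begin{itemize}
\item Once there are many blocks, their sumset is so rich that most $F_i$ are \emph{absorbed}: many disjoint groups of other blocks each generate a translate of several copies of $F_i-F_i$. This takes the place of the long arithmetic progression.
\item Let $Z$ be the set of integers from which an undecided sum can be reached without block $i$. A surviving large integer of block $i$ lies outside $Z$ but close to it, so the whole subproblem lives near the boundary of $Z$. Absorption and an inequality of Gyarmati, Matolcsi, and Ruzsa~\cite{GMR10} show that this boundary is thin.
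\end{itemize}

A general solution has many integers of many magnitudes. We reduce to the situation above by applying the two-layer color-coding of Bringmann~\cite{Bri17} recursively, to whole classes. Every level of the recursion loses a polylogarithmic factor, and we balance the number of levels against the number of blocks.

\subsection{Further Related Work}
Additive combinatorics has long been used for dense Subset Sum~\cite{GM91,BW21}. The approach of~\cite{CLMZ24a} led to an $\widetilde O(n+\sqrt{wt})$-time exact algorithm for Subset Sum~\cite{CLMZ24b}. The algorithm of~\cite{BN21} is based on a related dichotomy, derived from Kneser's theorem. Sumset inequalities have also been combined with sparse convolution for output-sensitive Subset Sum~\cite{BN20,BFN25}.

The recent $O(n+w^{1+o(1)})$-time algorithms for Subset Sum~\cite{CMZ26,JM26} use an inverse theorem of Conlon, Fox, and Pham~\cite{CFP23} to separate an easy interior from a thin boundary, and then cover the boundary by convex pieces. We share this viewpoint. Those algorithms, however, process a few exceptional integers independently of the others, which is not possible when they share classes. Our algorithm uses no inverse theorem and no convex geometry.

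\subsection{Paper Organization}
Section~\ref{sec:pre} fixes notation, states the two results we cite, and normalizes the instance. Section~\ref{sec:alg} computes the set of sums, and Section~\ref{sec:recover} recovers a solution. Section~\ref{sec:conclude} lists some open problems. Proofs that are routine are given in the appendices.

\section{Preliminary}\label{sec:pre}

\subsection{Notation and Definitions}
We work in the word RAM model, and logarithms are to base $2$. For reals $a$ and $b$, the set of integers from $a$ to $b$ is written $[a,b]$. For sets of integers $P$ and $Q$, let
\[
P+Q=\{p+q:p\in P,\ q\in Q\},\qquad P-Q=\{p-q:p\in P,\ q\in Q\}.
\]
For a positive integer $k$, the set $kP$ is the sum of $k$ copies of $P$. A sum of no sets is $\{0\}$. We often use the fact that adding a set that contains $0$ gives a superset.

An \emph{item} is a pair $(i,a)$ with $a\in A_i\setminus\{0\}$. Its class is $i$ and its \emph{value} is $a$. For a set $E$ of items, $\val(E)$ is the set of their values. A \emph{selection} is a vector $x$ with $x_i\in A_i$ for all $i$.

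\subsection{Sumset}
All sumsets are computed by the deterministic sparse convolution algorithm of Bringmann, Fischer, and Nakos. We state it with a slightly weaker bound, and allow negative integers by shifting the sets.

\begin{lemma}[\cite{BFN22}]\label{lem:sparse}
Let $M\geq2$. Given nonempty sets $P,Q\subseteq[-M,M]$, we can compute $P+Q$ in $O(|P+Q|\log^6M)$ time.
\end{lemma}

The only result we need from additive combinatorics is the following.

\begin{theorem}[\cite{GMR10}]\label{thm:gmr}
Let $Q_1,\ldots,Q_k$ be nonempty finite sets of integers, where $k\geq2$. Then
\[
|Q_1+\cdots+Q_k|^{k-1}\leq\prod_{j=1}^k\Big|\sum_{j'\neq j}Q_{j'}\Big|.
\]
\end{theorem}

It implies that, in a sum of many sets, some summand can be removed at almost no loss.

\begin{corollary}\label{cor:gmr}
Let $R,Q_1,\ldots,Q_r$ be nonempty finite sets of integers, where $r\geq1$ and $|Q_1+\cdots+Q_r|\leq N$. Let $W=R+Q_1+\cdots+Q_r$, and let $W_{-j}$ be the same sum without $Q_j$. Then $|W_{-j}|\geq N^{-1/r}|W|$ for some $j$.
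\end{corollary}
\begin{proof}
Theorem~\ref{thm:gmr}, applied to the $r+1$ sets, gives $|W|^r\leq N\prod_{j=1}^r|W_{-j}|$.
\end{proof}

\subsection{Problem Reduction}
\begin{lemma}\label{lem:reduce}
It suffices to prove Theorem~\ref{thm:main} when $0\in A_i\subseteq[0,t]$ for all $i$ and $t$ is larger than a fixed constant.
\end{lemma}
The proof is in Appendix~\ref{app:reduce}. We make these assumptions from now on.

\section{Computing the Set of Sums}\label{sec:alg}
The algorithm has two parts.
\begin{enumerate}[label=(\roman*)]
\item Color-coding gives a random tree with a set of sums at every node. With high probability, the set at the root contains all attainable sums up to $t$ (Section~\ref{sec:color}).
\item We compute these sets exactly and deterministically. The only expensive operation is inserting one large item into a subtree, and we make it fast by pruning (Sections~\ref{sec:absorb}--\ref{sec:insert}).
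\end{enumerate}

\subsection{Color Coding}\label{sec:color}
Let $B=2^{\lceil\sqrt{\log t\log\log t}\,\rceil}$, let $D$ be the least integer with $B^D>t$, and let $\lambda$ be the least power of $2$ that is at least $6\log t$. Since $D=O(\sqrt{\log t/\log\log t})$, we have
\begin{equation}\label{eq:params}
(\log t)^{O(D)}=B^{O(1)}=2^{O(\sqrt{\log t\log\log t})}.
\end{equation}
Let $\tau_j=t/B^j$, so that $\tau_0=t$ and $1/B\leq\tau_D<1$. For $j\in[1,D]$, let $E^j$ be the set of items whose value $a$ satisfies $\tau_j<a\leq\tau_{j-1}$.

Every node $v$ of the tree has a set $X_v$ of classes. The root has depth $0$ and has all the classes. A \emph{split} of $v$ into $q$ parts sends each class of $X_v$ to one of $q$ new children, uniformly and independently. A child may receive no class. We identify a split $\pi$ with its set of children.
\begin{itemize}
\item A node of even depth less than $2D$ has one split, into $B\lambda$ parts.
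\item A node of odd depth has $\lambda$ independent splits, each into $\lambda^2$ parts.
\item The nodes of depth $2D$ are the leaves.
\end{itemize}
For a set $E$ of items, $E_v$ denotes the items of $E$ whose class is in $X_v$.

We attach three kinds of sets to a node $v$. Informally, $G(v)$ holds the sums of items that are small for the depth of $v$. The set $H(v,E)$ holds the sums with one additional item from $E$. The set $F(v)$ is what $v$ passes to its parent.

\begin{definition}\label{def:sets}
For a leaf $v$, let $G(v)=\{0\}$ and $H(v,E)=\val(E_v)$. For a split $\pi$ and a child $u\in\pi$, let
\[
S_\pi=\sum_{u'\in\pi}F(u'),\qquad S_{\pi,u}=\sum_{u'\in\pi\setminus\{u\}}F(u').
\]
For an internal node $v$, with $\pi$ ranging over the splits of $v$, let
\[
G(v)=\bigcup_\pi S_\pi,\qquad H(v,E)=\bigcup_\pi\bigcup_{u\in\pi}\big(H(u,E)+S_{\pi,u}\big).
\]
Finally, let $F(v)=G(v)\cup H(v,E^j)$ if $v$ has depth $2j$ with $j\geq1$, and $F(v)=G(v)$ otherwise.
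\end{definition}

\begin{observation}\label{obs:basic}
The following hold for every node $v$ and all sets $E,E'$ of items.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item $0\in G(v)\subseteq F(v)$, and both $F(v)$ and $H(v,E)$ are subsets of $\sum_{i\in X_v}A_i$.
\item $H(v,E)=H(v,E_v)$ and $H(v,E\cup E')=H(v,E)\cup H(v,E')$.
\item $\val(E_v)\subseteq H(v,E)\subseteq\val(E_v)+G(v)$.
\end{enumerate}
\end{observation}
\begin{proof}
All three follow by induction from the leaves. For (i), the children in a split have disjoint sets of classes, and every class contains $0$. For (iii), use $0\in S_{\pi,u}$ and $G(u)+S_{\pi,u}\subseteq S_\pi\subseteq G(v)$.
\end{proof}

The next two lemmas are proved in Appendix~\ref{app:color}. Let $U=2Bt\lambda^{4D}$. By~\eqref{eq:params}, we have $U=tB^{O(1)}$, and $(2D+1)U\leq t^2$ because $t$ is large.

\begin{lemma}\label{lem:range}
There are numbers $\rho(v)\geq1$ such that $F(v)\subseteq[0,\rho(v)]$ for every node $v$, and such that the $\rho(v)$ of the nodes of any one depth add up to at most $U$. In particular, the tree has at most $(2D+1)U$ nodes.
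\end{lemma}

\begin{lemma}\label{lem:color}
With probability at least $1-t^{-2}$, the set $G(\mathrm{root})$ contains $(A_1+\cdots+A_m)\cap[0,t]$.
\end{lemma}

By Lemma~\ref{lem:range}, the sets $F(v)$ have a small total size. The obstacle is $H(v,E^j)$. Its definition refers to a set $H(u,E^j)$ for every descendant $u$ of $v$, and these sets contain values that are far larger than $\rho(u)$.

\subsection{Density and Absorption}\label{sec:absorb}
In this subsection and the next, $F_1,\ldots,F_q$ are arbitrary sets that contain $0$ and whose sum $S$ is a subset of $[0,U]$. Put $N=2U+1$ and $k=\lceil2\log N\rceil$. A \emph{group} is a set $I\subseteq[1,q]$ of indices, and $F_I=\sum_{i\in I}F_i$.

\begin{definition}
Let $I$ be a group with $i\notin I$. We say that $I$ \emph{nearly absorbs} $F_i$ if $|F_I+F_i|\leq\frac32|F_I|$. We say that $I$ \emph{absorbs} $F_i$ if $F_I$ contains a translate of $5(F_i-F_i)$.
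\end{definition}

The sumset is confined to $[0,U]$, so the summands cannot all make it grow substantially. We first turn this into many disjoint groups that nearly absorb one set.

\begin{lemma}\label{lem:nearly}
Some $F_i$ is nearly absorbed by each of $\lfloor q/k^3\rfloor$ pairwise disjoint groups.
\end{lemma}
\begin{proof}
Let $r=\lfloor q/k^3\rfloor$. We may assume $r\geq1$. Suppose that the lemma fails. For each $i$, take a maximal collection of pairwise disjoint groups of size $k-1$ that nearly absorb $F_i$, and let $T_i$ be their union. Then $i\notin T_i$ and $|T_i|\leq(r-1)(k-1)$.

Let $J$ be any set of $k$ indices. By Corollary~\ref{cor:gmr} with $R=\{0\}$, there is $i\in J$ with
\[
|F_J|\leq N^{1/k}|F_{J\setminus\{i\}}|\leq\sqrt2\,|F_{J\setminus\{i\}}|.
\]
So $J\setminus\{i\}$ nearly absorbs $F_i$, and by maximality it meets $T_i$. Thus every such $J$ contains a pair $(i,i')$ with $i'\in T_i$.

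Now choose $J$ uniformly at random. It contains a given pair with probability at most $k^2/q^2$. The expected number of pairs $(i,i')$ in $J$ with $i'\in T_i$ is therefore at most $q(r-1)(k-1)\cdot k^2/q^2<1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:boost}
If each of $5k$ pairwise disjoint groups nearly absorbs $F_i$, then their union absorbs $F_i$.
\end{lemma}
\begin{proof}
Let $P=F_i-F_i$, so that $|P|\leq N<2^k$. Let $I_1,\ldots,I_k$ be $k$ of the groups, and put $Q_j=F_{I_j}$. Consider $p=a-a'$ with $a,a'\in F_i$. Both $Q_j+a$ and $Q_j+a'$ lie in $Q_j+F_i$, which has at most $\frac32|Q_j|$ elements. Hence they share at least $\frac12|Q_j|$ elements. In other words, at least half of the elements $y\in Q_j$ satisfy $y+p\in Q_j$.

Choose $y_j\in Q_j$ uniformly and independently. For a fixed $p\in P$, the probability that $y_j+p\notin Q_j$ for all $j$ is at most $2^{-k}$. By a union bound, we can fix $y_1,\ldots,y_k$ so that every $p\in P$ has an index $j$ with $y_j+p\in Q_j$. Then
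\[
(y_1+\cdots+y_k)+P\subseteq Q_1+\cdots+Q_k.
\]
Apply this to five disjoint batches of $k$ groups, and add the five inclusions.
\end{proof}

\begin{lemma}\label{lem:absorb}
The sets can be renumbered so that, for every $i$, the set $F_i$ is absorbed by each of $\lfloor i/(5k^4)\rfloor$ pairwise disjoint groups.
\end{lemma}
\begin{proof}
We assign the numbers $i=q,q-1,\ldots,1$ in this order. When $i$ sets remain, Lemma~\ref{lem:nearly} gives one of them together with $\lfloor i/k^3\rfloor$ disjoint groups that nearly absorb it. Give this set the number $i$, and merge its groups in batches of $5k$ using Lemma~\ref{lem:boost}.
\end{proof}

The groups are used only in the analysis. The algorithm never has to find them.

\subsection{Pruning the Dense Part}\label{sec:prune}
Write $S_{-i}=\sum_{i'\neq i}F_{i'}$. Part (i) of the next lemma says that the values we discard contribute nothing new. Part (ii) says that the values we keep are sparse, even after sums and differences from their own block are added to them.

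\begin{lemma}\label{lem:prune}
Let $V_1,\ldots,V_q$ be finite sets of integers with union $V$. Define
\[
L=\bigcup_{i=1}^q(V_i+S_{-i}),\qquad Y=(V+S)\setminus L,\qquad V_i'=V_i\cap(Y-S).
\]
Then the following hold.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item $(V_i\setminus V_i')+S\subseteq L$ for every $i$.
\item $\displaystyle\sum_{i=1}^q|V_i'+2F_i-2F_i|\leq O(\log^5U\cdot\log 2q)\cdot|V+2S-2S|$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $a\in V_i\setminus V_i'$, then $a+S$ is a subset of $V+S$ that misses $Y$. This proves (i).

For (ii), we may assume that $Y\neq\emptyset$. Let $\mu=|V+2S-2S|$. Fix $i$, and let
\[
P=F_i-F_i,\qquad C=V_i'+2P,\qquad Z=Y-S_{-i},\qquad W=Z+3P.
\]
The set $P$ is symmetric and contains $0$. The $i$th term in (ii) is $|C|$, and $|C|\leq\mu$ because $F_i\subseteq S$. We claim that if $F_i$ is absorbed by $r\geq1$ pairwise disjoint groups $I_1,\ldots,I_r$, then
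\begin{equation}\label{eq:thin}
|C|\leq\frac{\ln N}{r}\cdot\mu.
\end{equation}

We first locate $C$. By the definition of $L$, the set $V_i+S_{-i}$ misses $Y$, and so
\begin{equation}\label{eq:outside}
V_i\cap Z=\emptyset.
\end{equation}
On the other hand, $V_i'\subseteq Y-S=Z-F_i\subseteq Z+P$. Therefore $C\subseteq W$.

Next we find a large subset of $W$ that avoids $C$. For each $j$, let $y_j$ be an integer with $y_j+5P\subseteq F_{I_j}$, and let
\[
W_{-j}=Y+3P-\sum_{i'\notin I_j\cup\{i\}}F_{i'}.
\]
Since $5P-y_j=-(y_j+5P)\subseteq-F_{I_j}$, we have
\begin{equation}\label{eq:inside}
(W_{-j}-y_j)+2P\subseteq Y-S_{-i}=Z.
\end{equation}
In particular, $W_{-j}-y_j\subseteq Z\subseteq W$. Suppose that $W_{-j}-y_j$ contained an element $a+p$ of $C$, where $a\in V_i'$ and $p\in2P$. Adding $-p\in 2P$ and using~\eqref{eq:inside} would give $a\in Z$, which contradicts~\eqref{eq:outside}. So $C$ and $W_{-j}-y_j$ are disjoint subsets of $W$, and
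\[
|C|\leq|W|-|W_{-j}|\qquad\text{for every }j.
\]

Now apply Corollary~\ref{cor:gmr} with $Q_j=-F_{I_j}$, and with $R$ equal to $Y+3P$ minus the sum of the sets $F_{i'}$, $i'\neq i$, that are in none of the groups. The full sum is $W$, the sum without $Q_j$ is $W_{-j}$, and $|Q_1+\cdots+Q_r|\leq|S|\leq N$. Hence
\[
|C|\leq(1-N^{-1/r})|W|\leq\frac{\ln N}{r}\,|W|.
\]
Finally, $Y\subseteq V+S$ and $y_1+3P\subseteq F_{I_1}\subseteq S$. It follows that $W+y_1\subseteq V+2S-S$, and so $|W|\leq\mu$. This proves~\eqref{eq:thin}.

Number the sets as in Lemma~\ref{lem:absorb}. For $i<5k^4$, we use the bound $|C|\leq\mu$. For the other indices, we use~\eqref{eq:thin} with $r=\lfloor i/(5k^4)\rfloor\geq i/(10k^4)$. The left-hand side of (ii) is then at most
\[
5k^4\mu+\sum_{i=1}^q\frac{10k^4\ln N}{i}\,\mu=O(\log^5U\cdot\log2q)\cdot\mu.\qedhere
\]
\end{proof}

\subsection{Inserting a Large Item}\label{sec:insert}
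Algorithm~\ref{alg:insert} computes $H(v,E)$. It assumes that $S_\pi$ and $S_{\pi,u}$ are available for all splits in the subtree of $v$. We define the \emph{size} of the call $\mathtt{Insert}(v,E)$ as
\[
\mu(v,E)=|\val(E)+2G(v)-2G(v)|.
\]

\begin{algorithm}[ht]
\caption{$\mathtt{Insert}(v,E)$}
\label{alg:insert}
\begin{algorithmic}[1]
\Statex \textbf{Input:} A node $v$ and a set $E$ of items whose classes are in $X_v$
\Statex \textbf{Output:} The set $H(v,E)$
\If{$E=\emptyset$ or $v$ is a leaf}
  \State \Return $\val(E)$
\EndIf
\State $H:=\emptyset$
\For{each split $\pi$ of $v$}
  \State $L:=\bigcup_{u\in\pi}(\val(E_u)+S_{\pi,u})$
  \State $Y:=(\val(E)+S_\pi)\setminus L$
  \State $E':=\{(i,a)\in E: a\in Y-S_\pi\}$
  \State $H:=H\cup L$
  \For{each $u\in\pi$}
    \State $H:=H\cup(\mathtt{Insert}(u,E'_u)+S_{\pi,u})$
  \EndFor
\EndFor
\State \Return $H$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:insert}
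Let $E$ be a nonempty set of items whose classes are in $X_v$.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item $\mathtt{Insert}(v,E)$ returns $H(v,E)$.
\item The calls that it makes directly have total size $O(\log^7t)\cdot\mu(v,E)$.
\item Apart from its recursive calls with a nonempty set of items, it takes $(B\mu(v,E)+|E|)\cdot\polylog t$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
The lemma is clear for a leaf. For an internal node, fix a split $\pi$. We apply Lemma~\ref{lem:prune} to the sets $F(u)$ and $V_u=\val(E_u)$, for $u\in\pi$. Its assumptions hold because $0\in F(u)$ and $S_\pi\subseteq F(v)\subseteq[0,U]$. The sets $L$ and $Y$ are those of the algorithm, and $V_u'=\val(E'_u)$.

(i) By induction, the recursive call at $u$ returns $H(u,E'_u)$. By Observation~\ref{obs:basic}(ii), the set $H(u,E)$ is the union of $H(u,E'_u)$ and $H(u,E_u\setminus E'_u)$. By Observation~\ref{obs:basic}(iii) and Lemma~\ref{lem:prune}(i),
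\[
H(u,E_u\setminus E'_u)+S_{\pi,u}\subseteq(V_u\setminus V'_u)+S_\pi\subseteq L.
\]
Moreover, $V_u\subseteq H(u,E)$, so $L\subseteq\bigcup_{u\in\pi}(H(u,E)+S_{\pi,u})$. The iteration for $\pi$ therefore adds exactly the set $\bigcup_{u\in\pi}(H(u,E)+S_{\pi,u})$, as Definition~\ref{def:sets} requires.

(ii) We have $G(u)\subseteq F(u)$ and $S_\pi\subseteq G(v)$. Since $\log U$ and $\log|\pi|$ are $O(\log t)$, Lemma~\ref{lem:prune}(ii) gives
\[
\sum_{u\in\pi}\mu(u,E'_u)\leq\sum_{u\in\pi}|V_u'+2F(u)-2F(u)|\leq O(\log^6t)\cdot\mu(v,E).
\]
The node has at most $\lambda=O(\log t)$ splits.

(iii) The node has at most $B\lambda^3$ children, and we compute $O(1)$ sumsets per child. Each of them is a subset of $\val(E)+S_\pi-S_\pi$, and so has at most $\mu(v,E)$ elements. All numbers have absolute value $O(U)$. By Lemma~\ref{lem:sparse}, the sumsets and the other set operations take $B\mu(v,E)\cdot\polylog t$ time. Each class at $v$ stores a pointer to its child in every split, so distributing and filtering the items takes $|E|\cdot\polylog t$ time.
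\end{proof}

\subsection{Putting Things Together}
\begin{lemma}\label{lem:time}
We can build the tree and compute $F(v)$ for all nodes $v$ in $(n+t)\cdot B^{O(1)}$ time.
\end{lemma}
\begin{proof}
A class belongs to at most $\lambda^D$ nodes of each depth. By Lemma~\ref{lem:range} and~\eqref{eq:params}, building the tree takes $(n+t)B^{O(1)}$ time.

We process the nodes from the leaves upward. For each split $\pi$ of an internal node $v$, we compute the sumsets of all prefixes and all suffixes of the list $(F(u))_{u\in\pi}$. This gives $S_\pi$, and each $S_{\pi,u}$ is the sum of one prefix and one suffix. We then obtain $G(v)$ as a union. These are $O(B\lambda^3)$ sumsets, all contained in $[0,\rho(v)]$. By Lemmas~\ref{lem:sparse} and~\ref{lem:range}, they take $tB^{O(1)}$ time over all nodes.

If $v$ has depth $2j$ with $j\geq1$, we also call $\mathtt{Insert}(v,E^j_v)$ to obtain $F(v)$. We refer to these as the \emph{initial} calls. By Observation~\ref{obs:basic}, both $\val(E^j_v)$ and $G(v)$ are subsets of $F(v)$, so the call has size at most $5\rho(v)+1\leq6\rho(v)$. The initial calls thus have total size at most $6DU$. The recursion has depth at most $2D$, and by Lemma~\ref{lem:insert}(ii), each level multiplies the total size by $O(\log^7t)$. So all calls together have size
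\[
U\cdot(\log t)^{O(D)}=tB^{O(1)}.
\]

It remains to count the items passed to the calls. An item belongs to exactly one set $E^j$. At any node, it can only appear in the call that descends from the initial call at the ancestor of depth $2j$. Hence it appears in at most $(2D+1)\lambda^D=B^{O(1)}$ calls. By Lemma~\ref{lem:insert}(iii), all calls take $(n+t)B^{O(1)}$ time.
\end{proof}

We return $G(\mathrm{root})\cap[0,t]$. By Observation~\ref{obs:basic}(i), this is always a subset of $(A_1+\cdots+A_m)\cap[0,t]$. By Lemma~\ref{lem:color}, it is the whole set with probability at least $1-t^{-2}$. Lemma~\ref{lem:time} and~\eqref{eq:params} give the running time in Theorem~\ref{thm:main}.

\section{Recovering a Solution}\label{sec:recover}
The absorbing groups only bound the running time, and every returned sum is built explicitly from items. A solution can therefore be read off the computation.

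\begin{lemma}\label{lem:recover}
Given $s\in G(\mathrm{root})$, we can find a selection with sum $s$ in $(n+t)\cdot B^{O(1)}$ time.
\end{lemma}
\begin{proof}
We store all intermediate sets in sorted order. The sets $Y$ and $Y-S_\pi$ are only used to filter items. Every set from which the output is assembled is $\{0\}$, a set of the form $\val(E)$, a union of stored sets, or the sumset of two stored sets that come from disjoint sets of classes.

We follow $s$ back through these operations. At a union, we find a set that contains the current number. At a sumset $P+Q$, we scan $P$ and search in $Q$ to split the number into two summands, and we continue with both. At $\val(E)$, we select an item of $E$ with the current value. Because the classes are disjoint at every sumset, we select at most one item from each class. All other classes contribute $0$.

This process enters each node of the tree at most once and scans each stored set at most once. Its running time is thus within a factor $O(\log t)$ of the bound in Lemma~\ref{lem:time}.
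\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Conclusion}\label{sec:conclude}
We have shown that the attainable sums of Multiple-Choice Subset Sum can be listed in almost-linear time. We leave open whether the overhead can be made polylogarithmic, and whether the color-coding, which is the only randomized step, can be removed. It would also be interesting to extend two other results on Subset Sum to the multiple-choice setting: the $O(n+w^{1+o(1)})$-time algorithms of~\cite{CMZ26,JM26} and the $\widetilde O(n+1/\eps)$-time weak approximation scheme of~\cite{CLMZ24a}.

\appendix

\section{Problem Reduction}\label{app:reduce}
\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
If $t$ is bounded by a constant, dynamic programming takes $O(n)$ time. Otherwise, let $s_0=\sum_i\min(A_i)$, and let $A_i'=(A_i-\min(A_i))\cap[0,t]$. Then $0\in A_i'\subseteq[0,t]$. A number $s\leq t$ is attainable for the classes $A_i$ if and only if $s-s_0$ is attainable for the classes $A_i'$. So we list the sums up to $t$ for the new classes, add $s_0$ to each, and discard those that exceed $t$. Selections are translated back in the same way.
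\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vector}]
Let $M=dt+1$. For $a\in\mathbb Z^d_{\geq0}$, define
\[
\varphi(a)=\sum_{j=1}^{d-1}a_jM^{j-1}+\|a\|_1M^{d-1}.
\]
This map is additive. If $\|a\|_1\leq dt$, then $\varphi(a)<M^d$ and its digits in base $M$ are $a_1,\ldots,a_{d-1},\|a\|_1$, which determine $a$. If $\|a\|_1>dt$, then $\varphi(a)\geq M^d$. We apply Theorem~\ref{thm:main} to the classes $\varphi(A_i)$ with target $M^d-1=O(t^d)$. We then decode the returned sums and keep those in $[0,t]^d$.
\end{proof}

\section{Details for Color-Coding}\label{app:color}
\begin{proof}[Proof of Lemma~\ref{lem:range}]
Let $\gamma_j=B\tau_j(2\lambda^3)^{D-j}$ for $j\in[0,D]$. Then $\gamma_j\geq B\tau_D\geq1$. For $j<D$, we also have $\tau_j\leq\gamma_{j+1}$ and $\gamma_j=2B\lambda^3\gamma_{j+1}$. Define $\rho(v)=2\gamma_j$ at depth $2j$, and $\rho(v)=2\lambda^2\gamma_{j+1}$ at depth $2j+1$.

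We show by downward induction on $j$ that $G(v)\subseteq[0,\gamma_j]$ at depth $2j$. This is clear for the leaves. Suppose that it holds at depth $2j+2$. For a node $z$ of that depth, Observation~\ref{obs:basic}(iii) gives
\[
F(z)\subseteq[0,\tau_j+\gamma_{j+1}]\subseteq[0,2\gamma_{j+1}].
\]
A split at depth $2j+1$ adds $\lambda^2$ such sets, so $F(u)\subseteq[0,2\lambda^2\gamma_{j+1}]$ for every node $u$ of that depth. The split at depth $2j$ adds $B\lambda$ of the latter sets, so $G(v)\subseteq[0,\gamma_j]$. Along the way, we have shown $F(v)\subseteq[0,\rho(v)]$ for every node other than the root. At the root, $F$ and $G$ coincide.

There are $(B\lambda^4)^j$ nodes of depth $2j$. Since $2\lambda^3\leq\lambda^4$, their bounds $\rho(v)$ add up to
\[
2(B\lambda^4)^j\gamma_j=2Bt\,\lambda^{4j}(2\lambda^3)^{D-j}\leq U.
\]
There are $B\lambda$ times as many nodes of depth $2j+1$, and their bounds add up to $(B\lambda^4)^j\gamma_j\leq U$.
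\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:color}]
Fix a selection $x$ with sum at most $t$, and write $x(v)=\sum_{i\in X_v}x_i$. Call a class $i$ \emph{$j$-large} if $x_i>\tau_j$. Call a node $v$ of depth $2j$ \emph{good} if $X_v$ contains at most one $j$-large class and the numbers $x_i$ of its other classes add up to at most $\lambda\tau_j$. The root is good and has no $0$-large class.

Let $v$ be a good node of depth $2j<2D$, and let $u$ be a child of $v$. Define the load of $u$ as
\[
\ell(u)=\sum_{i\in X_u:\ x_i\leq\tau_j}\min\Big\{1,\frac{x_i}{\tau_{j+1}}\Big\}.
\]
Given $X_v$, this is a sum of independent random variables with values between $0$ and $1$. Its expectation is at most $\lambda\tau_j/(B\lambda\tau_{j+1})=1$. Since $4^y\leq1+3y$ for $0\leq y\leq1$, we get $\mathbb E[4^{\ell(u)}]\leq e^3$. Therefore
\[
\Pr[\ell(u)\geq\lambda]\leq e^34^{-\lambda}\leq2^{-\lambda}.
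\]

Suppose that $\ell(u)<\lambda$. Then $X_u$ contains at most $\lambda$ classes that are $(j+1)$-large, counting the $j$-large class if there is one. The numbers $x_i$ of its other classes add up to less than $\lambda\tau_{j+1}$. A split of $u$ sends the $(j+1)$-large classes to distinct children with probability at least $1-\binom{\lambda}{2}/\lambda^2\geq\frac12$. In that case all children in the split are good, and we call the split good. The $\lambda$ splits of $u$ are independent. So, given that $v$ is good, the probability that $u$ has no good split is at most $2\cdot2^{-\lambda}\leq2t^{-6}$.

The tree has at most $t^2$ nodes. Hence, with probability at least $1-2t^{-4}$, every child of every good internal node has a good split. Assume that this happens. We prove the following for every good node $v$ of depth $2j$, by downward induction on $j$.
\begin{enumerate}[label=(\alph*)]
\item If $X_v$ has no $j$-large class, then $x(v)\in G(v)$.
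\item If $X_v$ has a $j$-large class $i^*$, then $x(v)\in H(v,E)$ for every $E$ that contains the item $(i^*,x_{i^*})$.
\end{enumerate}
At a leaf, $\tau_D<1$, so every class with $x_i\neq0$ is $D$-large and both statements are immediate.

Let $j<D$. For each child $u$ of $v$, fix a good split, and consider a node $z$ in it. If $z$ has no $(j+1)$-large class, then $x(z)\in G(z)$ by (a). If it has one that is not $j$-large, then the corresponding item is in $E^{j+1}$, and $x(z)\in H(z,E^{j+1})$ by (b). In both cases, $x(z)\in F(z)$. The only remaining case is $i^*\in X_z$, and then $x(z)\in H(z,E)$ by (b).

By Definition~\ref{def:sets}, it follows that $x(u)\in F(u)$ for every child $u$ that does not contain $i^*$, and $x(u)\in H(u,E)$ for the child that does, if there is one. Applying the definition once more, at $v$, gives (a) and (b).

At the root, (a) says that the sum of $x$ is in $G(\mathrm{root})$. We fix one selection for each of the at most $t+1$ attainable sums and take a union bound. The failure probability is at most $2(t+1)t^{-4}\leq t^{-2}$.
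\end{proof}

\end{document}
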